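# Quasi-Periodic Solutions of the Massless Nonlinear Wave Equation in Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two arithmetic conditions on a finite set of wave vectors under which the nonlinear wave equation on $\mathbb T^d$, with no mass, potential or external parameter, has time quasi-periodic solutions. As a consequence, $u_{tt}-\Delta u\pm u^{2p+1}=0$ has smooth quasi-periodic solutions with any number $b$ of frequencies, for every $d\ge2$ and every $p\ge1$. For the cubic equation, such solutions bifurcate near almost every choice of the $b$ amplitudes.

**Contents**

1. Introduction and statement of the theorems
2. The first step: resonances on the light cone and the parameters
3. The subsequent scales
4. Proof of Theorem 1
5. The $Q$-equations and the cubic nonlinearity

## 1. Introduction and statement of the theorems

This paper concerns the wave equation on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge 2$:
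$$\partial_t^2u-\Delta u+f(u)=0,\qquad f(u)=\varsigma u^{2p+1}+O(u^{2p+3}),\quad \varsigma=\pm1.\tag{1.1}$$
Here $f$ is odd and real analytic near $0$, and $p\geq1$ is any integer.

Fix nonzero vectors $j_1,\dots,j_b\in\mathbb Z^d$. Put $\omega^{(0)}=(|j_1|,\dots,|j_b|)$, and $Jn=\sum n_kj_k$ for $n\in\mathbb Z^b$. For arbitrary periodic profiles $V_k$, the linear equation is solved by
$$u^{(0)}(t,x)=\sum_{k=1}^bV_k(j_k\cdot x-|j_k|t).\tag{1.2}$$
Let $\mathbb O$ and $\mathbb E$ be the sets of $n\in\mathbb Z^b$ with $\sum n_k$ odd and even, respectively. We look for small solutions of (1.1) of the form
$$u=\varepsilon\sum_{n\in\mathbb O}U(n)e^{i(Jn\cdot x-n\cdot\omega t)},\qquad \omega=\omega^{(0)}+\delta\lambda,\quad\delta=\varepsilon^{2p},\tag{1.3}$$
with $U(n)=U(-n)$ real. Sequences on $\mathbb Z^b$ are identified with functions of $\theta\in\mathbb T^b$. We use the algebra norms
$$\|U\|_\rho=\sum_n e^{\rho|n|^{1/2}}|U(n)|,\qquad \|U\|=\|U\|_0,\qquad |n|=\max_k|n_k|.$$

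For points $\xi=(\sigma,j)$ of $\mathbb R^{1+d}$ write
$$[\xi,\xi']=j\cdot j'-\sigma\sigma',\qquad D(\xi)=[\xi,\xi]/\delta,\qquad \hat n=(\omega\cdot n,Jn).$$
With $f_\varepsilon(y)=\varepsilon^{-2p-1}f(\varepsilon y)$, equation (1.1) becomes
$$F(U)(n):=D(\hat n)U(n)+f_\varepsilon(U)(n)=0,\qquad n\in\mathbb O.\tag{1.4}$$
Its bi-characteristics are $\mathcal C=\{n: |Jn|^2=(\omega^{(0)}\cdot n)^2\}$.

We impose two conditions on the wave vectors.

**(i) No vertex.** $Jn\ne0$ for all $n\in\mathbb O$.

**(ii) Independence.** The numbers $1$ and $|j_k||j_l|$, $k<l$, are linearly independent over $\mathbb Q$.

*Remark.* Both conditions hold if the $|j_k|^2$ are distinct odd primes.

The first condition keeps the spectrum of $u$ away from the tip of the light cone. The second implies that $\mathcal C$ is exactly the union of the $b$ coordinate axes. It also limits the size of connected sets near the cone (Lemmas 2.1 and 2.4).

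The axes cannot be removed, since every harmonic of a plane wave is resonant. On them
$$D(\hat n)=-m^2(2|j_k|\lambda_k+\delta\lambda_k^2),\qquad n=me_k.\tag{1.5}$$
Restricting (1.4) to $\mathcal C$ and letting $\varepsilon\to0$ gives the $Q$-equations
$$\nu_kV_k''+\mathsf E_k\big(V^{2p+1}\big)=0,\qquad V=\sum_{l}V_l(\theta_l),\quad \nu_k=2\varsigma|j_k|\lambda_k,\tag{1.6}$$
for $k=1,\dots,b$. Here $\mathsf E_k$ is the average over all angles except $\theta_k$, and each $V_k$ is even with $V_k(\theta+\pi)=-V_k(\theta)$.

We call a solution *non-degenerate* if all $\nu_k>0$, all $V_k\neq0$, and the linearization of (1.6) in $V$ has no nonzero solution with the same symmetries.

**Theorem 1.** *Assume (i, ii), and let $(\lambda^*,V^*)$ be a non-degenerate solution of (1.6). There is a cube $\mathcal B$ centered at $\lambda^*$, on which $V^*$ continues to an analytic family of solutions $V(\lambda)$, with the following property. For every small $\varepsilon>0$ there is a set $\mathcal G_\varepsilon\subset\mathcal B$ with*
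$$\operatorname{meas}(\mathcal B\setminus\mathcal G_\varepsilon)\le C/|\log\varepsilon|$$
*such that, for $\lambda\in\mathcal G_\varepsilon$, the vector $\omega=\omega^{(0)}+\varepsilon^{2p}\lambda$ is Diophantine and (1.1) has a solution (1.3) with*
$$\|U-V(\lambda)\|_1\le\varepsilon .$$

These solutions are Gevrey, and they have exactly $b$ independent frequencies. The next two theorems show that the hypotheses can be met.

**Theorem 2.** *For every $d\ge2$, $p\geq 1$ and $b\ge1$, equation (1.1) has small Gevrey quasi-periodic solutions with $b$ independent frequencies, whose spatial Fourier support spans a space of dimension $\min(b,d)$. The admissible $(j_1,\dots,j_b)$ have density one among the $b$-tuples with all $|j_k|^2$ odd.*

**Theorem 3.** *Let $p=1$. For every $w\in(0,\infty)^b$, system (1.6) has exactly one solution $(\nu,V)$ with $\nu_k>0$ such that each $V_k$ has minimal period $2\pi$, mean square $w_k$, and $V_k(0)>0$. It is non-degenerate outside the zero set of a nonzero real analytic function of $w$.*

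*Remark.* Theorem 2 covers both signs and all energy supercritical odd powers. For $f(u)=u^{2p}$ the mean of $u$ is concave in $t$, so there are no nonzero quasi-periodic solutions. We make no claim about linear stability.

For the massless equation in $d=1$, periodic solutions were constructed in [LS, GMP, BB1]. Two-frequency solutions are due to Procesi [P], in dimensions one and two, and to Baldi [Ba]; the cubic system (1.6) with $b=2$ arises there. Yuan [Y] found tori in $d=1$ near a spatially constant oscillation.

In higher dimension, the existing theory with many frequencies uses a Fourier multiplier [B2], a potential [BB3], or the mass term of the Klein–Gordon equation [W2]. Each of these removes the resonance of a wave with its own harmonics. We know of no earlier result for (1.1) that gives arbitrarily many frequencies and dependence on more than one space variable.

*Proof of Theorem 2.* Proposition 5.1 provides a non-degenerate solution of (1.6) for all $b$ and $p$. By Theorem 1 it remains to check (i, ii).

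If all $|j_k|^2$ are odd and $n\in\mathbb O$, the coordinates of $Jn$ have odd sum. This gives (i).

Square roots of distinct square-free integers are linearly independent over $\mathbb Q$. So (ii) fails only if the product of two or four of the $|j_k|^2$, with distinct indices, is a square. Suppose all $|j_k|\le R$. Once the other vectors are fixed, such a relation leaves at most $R$ values for $|j_k|^2$. Each value is taken by $O(R^{d-3/2})$ vectors. Hence (ii) fails for a proportion $O(R^{-1/2})$ of the tuples. The proportion with rank less than $\min(b,d)$ is $O(R^{-1})$. $\square$

*Outline of the proof of Theorem 1.*

The guiding idea comes from Wang's paper [W1] on the resonant Schrödinger equation. Geometric conditions on the Fourier support of $u^{(0)}$ control the connected sets on the characteristic variety. This allows a first step without parameters, after which amplitude-frequency modulation supplies them.

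For (1.1) the variety contains lines, so the convexity and the non-intersection condition of [W1] are both lost. We show that under (ii) the axes are the only degenerate directions. We put them into the $Q$-equations, and the modulation (1.5) then cuts each line into bounded pieces. The resulting separation estimates are uniform in $\varepsilon$. The use of independent square roots for wave equations is taken from [W2].

The remaining tools belong to the method of Craig–Wayne [CW] and Bourgain [B1, B2], which builds on [FS]. The chain argument and the eigenvalue variation follow [B1, B2, BB2]. The Cartan-type estimate for Schur complements and the removal of double resonances follow [B2, BG]. Parameters are excluded using only the limit of the Newton scheme, as in [BCP]. We prove the versions we need, because here the frequencies range over a set no larger than the perturbation.

From now on $x,y$ denote lattice points, and $\mathbf 1_x$ is the unit mass at $x$. Constants $C,c$ are independent of $\varepsilon$, which is always assumed small.

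## 2. The first step: resonances on the light cone and the parameters

Consider (1.6) on the space of even sequences on $\mathcal C\cap\mathbb O$ with $\||n|^2V\|_3<\infty$. This space contains $V^*$, since each $V_k^*$ solves an analytic ODE. The linearization is an injective compact perturbation of an isomorphism, hence invertible. The implicit function theorem gives a holomorphic family $V(\lambda)$. Thus $\lambda$ can serve as the parameter.

For a cube $K\subset\mathbb R^b$ of side $\ell$, let $K^*$ be the complex polydisc with the same center and radius $4\ell$. Fix $\mathcal B$ so small that, near the closure of $\mathcal B^*$, the family $V(\lambda)$ is holomorphic, its linearization is invertible, $V_k\ne0$, and $|\lambda_k|\ge c$.

Fix $M\ge4$ such that
$$\|f_\varepsilon'(U)\|_1\le M/4\qquad\text{whenever }\|U-V(\lambda)\|_1\le1,\ \lambda\in\mathcal B^*.$$
Call $\xi$ *singular* if $|D(\xi)|\le M$. Let $\mathcal J=J\mathbb O$. By (i), $|j|\ge1$ on $\mathcal J$. Hence
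$$(\sigma,j)\in\mathbb R\times\mathcal J\text{ singular}\ \Longrightarrow\ \big||\sigma|-|j|\big|\le M\delta.\tag{2.1}$$

**Lemma 2.1.** *Let $n^1,\dots,n^r\in\mathbb Z^b$ have linearly independent images $Jn^a$. Then $G(\omega)=\det([\hat n^a,\hat n^{a'}])$ is an integer polynomial of degree at most $2$. If $G(\omega^{(0)})=0$, then $r=1$ and $n^1$ lies on a coordinate axis.*

*Proof.* Let $E$ be the span of the $Jn^a$. There are rational vectors $v_k\in E$ with $v_k\cdot Jn^a=n^a_k$ for all $a$. They satisfy
$$z=\sum_k(v_k\cdot z)j_k\qquad(z\in E),\tag{2.2}$$
because this holds for $z=Jn^a$. Since $\omega\cdot n^a=(\sum\omega_kv_k)\cdot Jn^a$, we have
$$G(\omega)=\det(Jn^a\cdot Jn^{a'})\Big(1-\big|\sum_k\omega_kv_k\big|^2\Big).$$

If $G(\omega^{(0)})=0$, condition (ii) gives $v_k\cdot v_l=0$ for $k\ne l$, and $\sum|j_k|^2|v_k|^2=1$. Taking $z=v_k$ in (2.2) gives $v_k=|v_k|^2j_k$. So $|j_k||v_k|=1$ whenever $v_k\neq0$. Therefore exactly one $v_k$ is nonzero, and all $n^a$ lie in $\mathbb Ze_k$. $\square$

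Multiplying by $|j_1|$ and using (ii), we see that the $|j_k|$ are rationally independent. Together with the case $r=1$ of the lemma, this shows that $\mathcal C$ is the union of the axes.

We shall use Liouville's inequality: a nonzero algebraic integer of degree at most $g$, whose conjugates are bounded by $H\ge1$, has modulus at least $H^{-g}$.

**Lemma 2.2.** *There are $c_0,C_1>0$ such that the following hold for $\lambda\in\mathcal B^*$.*

*(a) If $n\notin\mathcal C$ and $|n|\le\delta^{-c_0}$, then $|D(\hat n)|\ge c\delta^{-1}|n|^{-C}\ge\delta^{-1/2}$.*

*(b) Let $j\in\mathcal J$ and $\sigma=\pm|j|+\delta z$, where $z\in\mathbb C$ and $|z|\le26M$. If $x\in\mathbb E$ and $C_1|j|\le|x|\le\delta^{-c_0}$, then $(\sigma,j)+\hat x$ is not singular.*

*Proof.* (a) The algebraic integer $|Jn|^2-(\omega^{(0)}\cdot n)^2$ is nonzero, so its modulus is at least $c|n|^{-C}$. Replacing $\omega^{(0)}$ by $\omega$ changes it by $O(\delta|n|^2)$.

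(b) Put $\sigma'=\pm|j|+\omega^{(0)}\cdot x$ and $j'=j+Jx\in\mathcal J$. If $|j'|^2\neq\sigma'^2$, argue as in (a), in a field of degree at most $2^{b+1}$.

Otherwise $\pm|j|+\sum x_l|j_l|$ equals $|j'|$ or $-|j'|$. Group the terms according to the square-free parts of their squares. The $|j_l|$ fall in distinct groups. Choose $k$ with $|x_k|=|x|>|j|$. The term $x_k|j_k|$ cannot be cancelled by $|j|$, so its group is that of $|j'|$. All other groups must cancel on the left, which gives $|x_l|\le|j|$ for $l\ne k$.

Hence $|\lambda\cdot x|\ge c|x|-C|j|$. With $\zeta=z+\lambda\cdot x$, and since $|\sigma'|=|j'|\geq1$,
$$|D((\sigma,j)+\hat x)|=|\zeta|\,|2\sigma'+\delta\zeta|\ge|\zeta|>M$$
if $C_1$ is large. $\square$

**Lemma 2.3.** *There are $\gamma,\tau>0$, independent of $\delta$, and a set $\mathcal D\subset\mathcal B$ with $\operatorname{meas}(\mathcal B\setminus\mathcal D)\le C\delta$, such that*
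$$|P(\omega)|\ge\gamma H^{-\tau}\tag{2.3}$$
*for $\lambda\in\mathcal D$ and every integer polynomial $P$ of degree at most $2$ and height $H$ with $P(\omega^{(0)})\ne0$. In particular, $|\omega\cdot n|\ge\gamma|n|^{-\tau}$ for $n\neq0$.*

*Proof.* For a suitable $\gamma\in(0,1)$ we have $|P(\omega^{(0)})|\ge2\gamma H^{-2^b}$. Also $|P(\omega)-P(\omega^{(0)})|\le C\delta H$. This proves (2.3) for $H\le\delta^{-c}$.

If $P$ is nonconstant, then as a polynomial in $\lambda$ it has a coefficient of modulus at least $\delta^2$. So (2.3) fails on a set of measure at most $C\delta^{-1}H^{-\tau/2}$. Sum over the polynomials with $H>\delta^{-c}$ and take $\tau$ large. $\square$

**Lemma 2.4.** *There is $C_0\geq1$ such that the following holds for all $\lambda\in\mathcal D$, $\xi\in\mathbb R\times\mathbb Z^d$ and $B\geq C$. Let $x^0,\dots,x^m\in\mathbb Z^b$ be distinct, with $|x^{i+1}-x^i|\le B$. Suppose that every $\xi_i=\xi+\hat x^i$ is singular, and that $Jx^i$ takes each value at most $B$ times. Then $m\le B^{C_0}$.*

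*Proof.* For an interval $I$ of indices, let $W_I\subset\mathbb R^b$ be the span of the $x^i-x^{i'}$ with $i,i'\in I$. We prove by induction on $r$ that $\dim W_I\le r$ implies $|I|\le B^{C(r)}$. The case $r=0$ is clear.

Let $\dim W_I=r$ and $|I|>B^{C(r-1)}$. Each $i\in I$ lies in a subinterval $I'$ with $\lfloor B^{C(r-1)}\rfloor+1$ elements, and $W_{I'}=W_I$ by induction. Thus $W_I$ has a basis $n^a=x^{i_a}-x^i$ with $|n^a|\le Y:=B^{C(r-1)+1}$. Since $\xi_i$ and $\xi_i+\hat n^a$ are singular,
$$|[\xi_i,\hat n^a]|\le CY^2.\tag{2.4}$$
There are three cases.

*$W_I$ is a coordinate axis.* Along a line parallel to it, $D$ is a quadratic polynomial whose leading coefficient is bounded away from zero, as in (1.5). It has modulus at most $M$ at no more than $C$ integers. So $|I|\le C$.

*$J$ is not injective on $W_I$.* An integer combination $n\neq0$ of the $n^a$, with coefficients at most $Y^C$, satisfies $Jn=0$. By (2.3) and (2.4), the time component of $\xi_i$ is at most $Y^C$. As $\xi_i$ is singular, $|\xi_i|\le Y^C$.

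*Otherwise.* Lemmas 2.1 and 2.3 give $|G(\omega)|\ge Y^{-C}$. So the form $[\cdot,\cdot]$ is non-degenerate on the image $\hat W_I$ of $W_I$. Let $\pi$ be the projection onto $\hat W_I$ that is orthogonal for this form. By (2.4) and Cramer's rule, $|\pi\xi_i|\le Y^C$ for every $i\in I$. Moreover $\xi_i-\xi_{i'}=\pi(\xi_i-\xi_{i'})$.

In the last two cases the $Jx^i$, $i\in I$, lie in a ball of radius $Y^C$. The multiplicity hypothesis gives $|I|\le BY^{C}$. $\square$

We now solve the $P$-equations, which are the equations off $\mathcal C$, to first order.

**Proposition 2.5.** *(a) There is an even sequence $U^{(1)}(\lambda)$ on $\mathbb O$, holomorphic on $\mathcal B^*$ and real for real $\lambda$, with*
$$\|U^{(1)}-V\|_2\le C\delta,\qquad\|F(U^{(1)})\|_2\le C\varepsilon^2.$$

*(b) Let $\lambda\in\mathcal B$, and let $U$ be real and even on $\mathbb O$ with $\|U-V(\lambda)\|_1\le\varepsilon$. For each $n\in\mathbb O$ with $|n|\le\delta^{-c_0}$ there is a real $g_n$, supported within distance $C$ of $n$, such that*
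$$\|g_n\|\le C,\qquad\|F'(U)g_n-\chi_n\|\le1/4 .$$
*Here either $\chi_n=\mathbf 1_n$, or $|n|\le C$ and $\chi_n=\frac12(\mathbf 1_n+\mathbf 1_{-n})$.*

*Proof.* (a) Put $U^{(1)}=V$ on $\mathcal C$. Put $U^{(1)}(n)=-\varsigma(V^{2p+1})(n)/D(\hat n)$ for $n\notin\mathcal C$ with $|n|\le\delta^{-c_0}$, and $U^{(1)}=0$ elsewhere. The estimates follow from Lemma 2.2(a), (1.5), (1.6), and $f_\varepsilon(y)=\varsigma y^{2p+1}+O(\varepsilon^2)$.

(b) If $\hat n$ is not singular, take $g_n=\mathbf 1_n/D(\hat n)$. Otherwise $n\in\mathcal C$ and $|n|\le C$.

In that case let $A_0=\varsigma(2p+1)V^{2p}$. The limit of $F'(U)$ on even sequences on $\mathcal C$ is $\varsigma$ times the linearization of (1.6), so it is invertible. Apply its inverse to $\frac12(\mathbf 1_n+\mathbf 1_{-n})$, and truncate at a large fixed radius $m_1$. Call the result $g$. Set $g_n=g$ on $\mathcal C$, and
$$g_n(x)=-(A_0*g)(x)/D(\hat x)\qquad(x\notin\mathcal C,\ |x|\le m_1),$$
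with $g_n=0$ elsewhere. The truncation errors are at most $1/8$ for $m_1$ large, uniformly in $\lambda$. All other errors tend to $0$ with $\varepsilon$. $\square$

## 3. The subsequent scales

This section is linear. Its aim is to extend Proposition 2.5(b) to all $n$.

Let $A(\lambda)$, $\lambda\in\mathcal B$, be real even sequences on $\mathbb E$ with $\|A(\lambda)\|_1\le M/4$. They may be discontinuous in $\lambda$. We assume the following, with a constant $\kappa\geq 1$ independent of $\delta$.

**(H)** Let $h\ge|\log\delta|$, and let $K$ be a half-open dyadic subcube of $\mathcal B$ of side at most $\exp(-(\log h)^\kappa)$. Then there is a holomorphic family $A^h$ on $K^*$ of even sequences on $\mathbb E$, real for real $\lambda$, with $\|A^h\|_1\le M/4$ on $K^*$ and $\|A-A^h\|\le e^{-h}$ on $K$.

For $\xi\in\mathbb R\times\mathcal J$ define the real symmetric operator
$$(T^\xi g)(x)=D(\xi+\hat x)g(x)+(A*g)(x),\qquad x\in\mathbb E.$$
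Set
$$C_2=5C_0+6,\qquad\alpha=b(C_2+1)+4,\qquad\beta=\kappa+3\alpha^2+2,\qquad\Gamma(N)=e^{(\log N)^\beta}.$$
Note that $\alpha$ does not depend on $\kappa$.

We say that $\xi$ is *$N$-good* at $\lambda$ if there is $g$ with
$$\operatorname{supp}g\subset\{|x|\le N^{5\alpha}\},\qquad\|g\|\le e^{N^\alpha},\qquad\|T^\xi g-\mathbf 1_0\|\le1/4.\tag{3.1}$$
Otherwise $\xi$ is *$N$-bad*. We may take $g$ real. Nonsingular points are good at every scale, and $N$-good points are good at all larger scales.

If $\xi+\hat x$ is good, translation of its $g$ gives a sequence $g_x$ with $\|T^\xi g_x-\mathbf 1_x\|\le1/4$. We call $g_x$ a *column* at $x$.

**Proposition 3.1.** *Assume (H). For every integer $N\ge N_*=\lceil|\log\delta|\rceil$ there are a set $E_N\subset\mathcal B$ of measure at most $2N^{-2}$ and, for each $j\in\mathcal J$, at most $\Gamma(N)$ real functions $s^N_{j,i}$ on $\mathcal B$, with Lipschitz constants at most $\Gamma(N)$, such that the following holds. If*
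$$\lambda\in\mathcal B_N:=\mathcal D\setminus\bigcup_{N_*\le N'\le N}E_{N'}$$
*and $(\delta s,j)$ is $N$-bad at $\lambda$, then $|s-s^N_{j,i}(\lambda)|\le e^{-N}$ for some $i$.*

We first prove a lemma that places the zeros of an analytic function on Lipschitz graphs. The zeros need not be simple or real.

**Lemma 3.2.** *Let $K$ be a cube of side $\ell$, and let $H,h\ge1$ and $0<\eta<1$. Let $\psi(z,\lambda)$ be holomorphic on $\{|z|<8\}\times K^*$, with $|\psi|\le e^H$, and with $|\psi(0,\lambda)|\ge e^{-H}$ on $K$. Then there are $m\le CHh$ real functions $r_i$ on $K$ such that*
$$|\psi(z,\lambda)|\ge e^{-CHh}\qquad\text{if }|z|\le1,\ \lambda\in K,\ \min_i|\operatorname{Re}z-r_i(\lambda)|\ge e^{-h}.$$
*Outside a set of measure at most $\eta\ell^b$, all the $r_i$ are Lipschitz with constant $Cm^3/(\eta\ell)$.*

*Proof.* Let $m=\lceil C'Hh\rceil$ with $C'$ large. Let $P$ be the Taylor polynomial of $\psi$ of degree less than $m$ in each variable, plus $(z/8)^m$. Then $|P-\psi|\le Ce^H2^{-m}$ for $|z|\le4$ and $\lambda\in K$.

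By Jensen's formula, $P(\cdot,\lambda)$ has at most $CH$ zeros in $|z|\le2$. Divide them out and apply Harnack's inequality. This gives $|P|\ge e^{-CHh}$ at all points of the unit disc at distance at least $e^{-h}$ from the zeros, with $C$ independent of $C'$. The lower bound for $\psi$ follows.

Let $r_1\le\dots\le r_m$ be the real parts of the zeros of $P(\cdot,\lambda)$, truncated to $[-2,2]$. They are continuous, since the leading coefficient of $P$ in $z$ is constant.

Freeze all parameters except $\lambda_k$, and let $a\in(-2,2)$. The real algebraic set $\{(y,\lambda_k):P(a+iy,\lambda)=0\}$ in the plane has at most $Cm^2$ components [M]. Hence $\bigcup_i\{r_i=a\}$ is a union of at most $Cm^2$ intervals. For all but countably many $a$ it has measure zero, so these intervals are points. The Banach indicatrix formula then bounds the variation of $r_i$ on the segment by $Cm^2$.

Thus $r_i$ has total variation at most $Cm^2\ell^{b-1}$ on $K$. A function of total variation $v$ on a cube is $L$-Lipschitz outside a set of measure $Cv/L$, by the maximal inequality (see [AFP, Ch. 5]). Take $L=Cm^3/(\eta\ell)$. $\square$

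*Proof of Proposition 3.1.* We use induction on $N$, with $\mathcal B_{N_*-1}=\mathcal D$. All scales are large, since $\delta$ is small. Put
$$N_0=\lceil(\log N)^2\rceil,\qquad N_1=\lceil(\log N)^{3\alpha}\rceil.$$
Then $N_1^{5\alpha}\le N$ and $\Gamma(N_1)\le N$.

Call $N$ *initial* if $N\le\delta^{-c_1}$. Here $c_1>0$ is so small that initial scales satisfy
$$N^{5\alpha}\le\delta^{-c_0},\qquad \gamma N^{-\tau C_2}>2M\delta.$$
At all other scales $N_*\le N_0\le N_1<N$, so the proposition is available at $N_0$ and $N_1$.

Partition $\mathcal B$ into dyadic cubes of side $\ell_0\asymp\exp(-(\log N)^{\beta-1})$. On each take the approximant $A^h$ with $h=2N^\alpha$. Subdivide these cubes into cubes $K$ of side $\ell\asymp\ell_0^2$. By Cauchy's estimate, $A^h$ varies by at most $C\ell_0$ on $K^*$.

It suffices to construct the functions on each $K$, with number and Lipschitz constants at most $\ell_0^{-C}$. Indeed, real Lipschitz functions extend to $\mathcal B$ with the same constant, and $\ell_0^{-C}\le\Gamma(N)$.

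*Step 1: the case $|j|\ge N^{C_2}$.*

Let $\tilde A$ be $A^h$ truncated to $|x|\le N^3$, so that $\|A-\tilde A\|\le e^{-3N}$ on $K$. Let $\tilde T$ be the corresponding operator at $\xi=(\delta s,j)$. Put
$$B=N^5,\qquad\Lambda=\{x\in\mathbb E:|x|\le2B^{C_0+1}\}.$$
The radius of $\Lambda$ is $2N^{C_2-1}\ll|j|$.

Consider either of the two intervals $|j|/2\le\pm\delta s\le2|j|$. There
$$\partial_sD(\xi+\hat x)=-2(\delta s+\omega\cdot x)$$
has one sign and modulus at least $|j|/2$, for all $x\in\Lambda$. So each ordered eigenvalue of the restriction $\tilde T_\Lambda$ is monotone in $s$, with slope at least $|j|/2$ in modulus. It has opposite signs at the two endpoints. Its Lipschitz constant in $\lambda$ is at most $C(|j|N^{C_2}+\ell_0^{-1})$. Hence its zero is a $C\ell_0^{-1}$-Lipschitz function of $\lambda$. We take these zeros as the $s^N_{j,i}$.

Let $\lambda\in K\cap\mathcal B_{N-1}$, and let $s$ be at distance more than $e^{-N}$ from all these zeros. We show that $\xi$ is $N$-good.

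Call $x$ *irregular* if $\xi+\hat x$ is singular (for $N$ initial) or $N_0$-bad (otherwise). We may assume that $0$ is irregular. By (2.1), $s$ then lies in one of the two intervals. Therefore $g=\tilde T_\Lambda^{-1}\mathbf 1_0$ satisfies $\sup|g|\le e^N$.

On the irregular points of $\Lambda$, the map $J$ takes each value at most $N$ times. To see this, note that distinct points of $\Lambda$ satisfy $|\omega\cdot(x-x')|\ge\gamma N^{-\tau C_2}$. For $N$ initial, (2.1) then gives multiplicity at most $2$. Otherwise $\gamma N^{-\tau C_2}>2\delta e^{-N_0}$, and the proposition at scale $N_0$ gives multiplicity at most $\Gamma(N_0)$.

Let $\mathcal S$ be the set of points joined to $0$ by chains of irregular points with steps at most $B$. Apply Lemma 2.4 to the initial segments of such chains. It gives $\mathcal S\subset\{|x|\le B^{C_0+1}\}$.

Suppose $N<\operatorname{dist}(y,\mathcal S)\le B$. Then $y$ is not irregular, and it has a column $g_y$ supported in $\Lambda\setminus\{0\}$. The error $\tilde Tg_y-\mathbf 1_y$ has norm at most $1/3$ and is supported within $2N^3$ of $y$. Since $(g,\tilde Tg_y)=(\tilde Tg,g_y)=0$, we get
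$$|g(y)|\le\tfrac13\max_{|y'-y|\le2N^3}|g(y')|.$$
Iteration gives
$$|g(y)|\le3^{-\lfloor N^2/5\rfloor}e^N\qquad\text{if }\ |\operatorname{dist}(y,\mathcal S)-B/2|\le N^3.\tag{3.2}$$

Let $g'$ be the restriction of $g$ to $\{\operatorname{dist}(\cdot,\mathcal S)\le B/2\}$. Then $\tilde Tg'-\mathbf 1_0$ is the commutator of $\tilde A*$ with this cutoff, applied to $g$. It involves only the values in (3.2), so its norm is at most $1/8$. Since $\|g'\|\le e^{2N}$, we may replace $\tilde A$ by $A$ and obtain (3.1).

*Step 2: columns in the case $|j|<N^{C_2}$.*

Now let $\tilde A$ be $A^h$ truncated to $|x|\le N^{3\alpha}$, so that $\|A-\tilde A\|\le2e^{-2N^\alpha}$ on $K$. Again write $\tilde T$ for the corresponding operator at $(\delta s,j)$. Put
$$X=N^{C_2+1},\qquad\Lambda=\{x\in\mathbb E:|x|\le N^{5\alpha}/2\}.$$

We shall remove from $\mathcal B_{N-1}$ a set of measure at most $N^{-2}$. For each $j$ and $K$ we then find at most $\ell_0^{-1}$ discs $|s-s_1|\le r$, with $r\le3M$. They cover all real $s$ for which $(\delta s,j)$ is $N$-bad at some remaining $\lambda\in K$.

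For each disc we find sequences $g_x$, $x\in\Lambda$, holomorphic on $\{|s-s_1|<8r\}\times K^*$ and supported within distance $N$ of $x$. With $R_x=\tilde Tg_x-\mathbf 1_x$, they will satisfy
$$\|g_x\|,\ \|R_x\|\le e^N,\qquad\qquad\|R_x\|\le\tfrac13\quad\text{if }|x|>X\text{ or }s=s_1.\tag{3.3}$$

*Suppose $N$ is initial.* We remove nothing. Take $s_1=\pm|j|/\delta+2iM$ and $r=3M$. These two discs suffice by (2.1). Write $D_x(s)=D((\delta s,j)+\hat x)$.

For $|x|>X$ take $g_x=\mathbf 1_x/D_x(s)$. Lemma 2.2(b) gives $|D_x(s)|>M$ on the larger disc.

For $|x|\le X$ take $g_x=\mathbf 1_x/D_x(s_1)$. Here $|D_x(s_1)|>M$, because
$$\big|\sigma^2-|j'|^2\big|\ge|j'|\,|\operatorname{Im}\sigma|$$
and $|\operatorname{Im}\lambda\cdot x|\leq1$ on $K^*$. Since $|\partial_sD_x|\le N^C$, (3.3) follows.

*Suppose $N$ is not initial.* Remove all $\lambda$ for which
$$\big|s^{N_0}_{j,i}(\lambda)+\omega\cdot x/\delta-s^{N_0}_{j+Jx,i'}(\lambda)\big|\le2e^{-N_0}\tag{3.4}$$
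for some $i,i'$, some $|j|<N^{C_2}$, and some $x\in\Lambda$ with $|x|>X$. We have $\omega\cdot x/\delta=\lambda\cdot x+\text{const}$. So along a suitable coordinate, the function in (3.4) is monotone with slope at least $|x|-2\Gamma(N_0)\ge1$. The total measure removed is at most $N^Ce^{-N_0}\le N^{-2}$.

Cover the two windows $|s\mp|j|/\delta|\le M$ by intervals $I$ of length $r=e^{-2N_0^\alpha}$. We need only keep those $I$ for which $(\delta s_0,j)$ is $N_0$-bad at $\lambda_0$, for some $s_0\in I$ and some remaining $\lambda_0\in K$.

Since (3.4) fails at $\lambda_0$, the points $(\delta s_0,j)+\hat x$ with $x\in\Lambda$ and $|x|>X$ are all $N_0$-good. We use their columns as $g_x$, independent of $(s,\lambda)$.

At $\lambda_0$, consider the set of $s$ for which some $(\delta s,j)+\hat x$ with $|x|\le X$ is $N_1$-bad. Its measure is at most $N^Ce^{-N_1}<r$. Choose $s_1\in I$ outside this set. For $|x|\le X$ we use the columns at $(s_1,\lambda_0)$, again held constant.

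On the supports of these columns, the diagonal entries have derivatives at most $N^C$ in $(s,\lambda)$. Both $N^Cre^{N_0^\alpha}$ and $N^C\ell_0e^{N_1^\alpha}$ tend to $0$. This proves (3.3).

*Step 3: the Schur complement.*

Fix one disc. Let $R$ be the matrix with columns $R_x$, and let $\mathcal M$ be the restriction of $1+R$ to $\ell^1(\Lambda)$. By (3.3), its block on $\{|x|>X\}$ has an inverse of norm at most $3/2$.

Let $S$ be the Schur complement on $\{|x|\le X\}$. It is a holomorphic matrix of size $Z\le(3X)^b$, and $\|S\|\le e^{2N}$. At $s=s_1$ we have $\|S^{-1}\|\le\|\mathcal M^{-1}\|\le3/2$.

We may therefore apply Lemma 3.2 to $\psi=\det S$, with $z=(s-s_1)/r$, with $H=2NZ$, and with $2N$ in place of $h$. Take $\eta=\ell_0^2$. The exceptional sets for all $j$, $K$ and discs then have total measure at most $N^{-2}$. Together with the set (3.4), they form $E_N$. The functions $s^N_{j,i}$ are the $\operatorname{Re}s_1+r\,r_i(\lambda)$.

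Let $\lambda\in K\cap\mathcal B_N$, and let $s$ be a real point of the disc at distance more than $e^{-N}$ from these functions. Cramer's rule gives
$$\|\mathcal M^{-1}\|\le e^{CN^2Z}\le e^{N^{\alpha-1}}.$$
Put $w=\mathcal M^{-1}\mathbf 1_0$, $g=\sum w(x)g_x$ and $v=\tilde Tg-\mathbf 1_0$. Then $v$ vanishes on $\Lambda$, and
$$v-w=Rw-\mathbf 1_0 .$$

Let $\|\cdot\|_*$ be the $\ell^1$ norm with weight $\exp(|x|/(10N^{3\alpha}))$. The supports of $v$ and $w$ are disjoint, and $R_x$ is supported within $2N^{3\alpha}$ of $x$. So (3.3) gives
$$\|v\|_*+\|w\|_*\le1+\tfrac12\|w\|_*+Ce^N\|w\|.$$
Hence $\|v\|_*\le e^{N^\alpha}$. As $v$ is supported outside $\Lambda$, it follows that $\|v\|\le\exp(N^\alpha-N^{2\alpha}/20)$.

Finally, $\|g\|\le e^{N^\alpha}$, and $g$ is supported in $|x|\le N^{5\alpha}$. Replacing $\tilde A$ by $A$ costs at most $2e^{-N^\alpha}$. So (3.1) holds. $\square$

**Corollary 3.3.** *Assume (H). There is $\mathcal G\subset\mathcal D$ with $\operatorname{meas}(\mathcal B\setminus\mathcal G)\le C/|\log\delta|$ such that, for $\lambda\in\mathcal G$, every $\hat n$ with $n\in\mathbb O$ and $|n|>\delta^{-c_0}$ is $N(n)$-good, where $N(n)=\lceil(\log|n|)^2\rceil$.*

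*Proof.* Let $\lambda\in\bigcap_N\mathcal B_N$. If $\hat n$ is $N(n)$-bad, then for some $i$
$$|\omega\cdot n/\delta-s^{N(n)}_{Jn,i}(\lambda)|\le e^{-N(n)}.$$
Since $\Gamma(N(n))\le|n|/2$, these conditions define a set of measure at most $C|n|e^{-N(n)}$. Sum over $n$, and add the measures of $\mathcal B\setminus\mathcal D$ and of the $E_N$. $\square$

## 4. Proof of Theorem 1

We define the iteration for every $\lambda\in\mathcal B$, skipping any step that cannot be performed. We then show that for most $\lambda$ no step is skipped.

*Definition of the iteration.* Put
$$\eta_q=e^{-(3/2)^q},\qquad\rho_q=1+1/q.$$
Let $q_0$ be the largest integer with $\eta_{q_0}\ge C\varepsilon^2$, where $C$ is the constant of Proposition 2.5(a). Then $q_0\to\infty$ as $\varepsilon\to0$, and $\eta_{q_0}\le C\varepsilon^{4/3}$.

The only cube of generation $q_0$ is $\mathcal B$, and $U_{q_0}=U^{(1)}$. For $q>q_0$, the cubes of generation $q$ are the dyadic cubes of side $\ell_q\asymp\exp(-q^{4\alpha})$.

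Let $K$ be a cube of generation $q+1$. We ask for a finitely supported even sequence $W$ on $\mathbb O$, holomorphic on $K^*$ and real for real $\lambda$, such that
$$\|W\|_{\rho_{q+1}}\le\eta_q^{9/10},\qquad\|F(U_q+W)\|_{\rho_{q+1}}\le\eta_{q+1}\qquad\text{on }K^*.\tag{4.1}$$
If there is one, choose it and put $U_{q+1}=U_q+W$. Otherwise put $U_{q+1}=U_q$.

For every $\lambda$ the limit $U=\lim U_q$ exists, and
$$\|U-U_q\|_1\le2\eta_q^{9/10},\qquad\|U-V\|_1\le C\varepsilon^{6/5}\le\varepsilon.$$
The family $A=f'_\varepsilon(U)$ satisfies (H) with $\kappa=4\alpha+1$. Indeed, one can take $A^h=f_\varepsilon'(U_q)$ for a suitable $q\le C\log h$.

Let $\mathcal G_\varepsilon$ be the set given by Corollary 3.3, and fix $\lambda_0\in\mathcal G_\varepsilon$. We prove by induction that (4.1) is solvable on the cube of each generation that contains $\lambda_0$. This gives $F(U(\lambda_0))=0$ and proves the theorem.

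*The inductive step.* Assume that $\|F(U_q)\|_{\rho_q}\le\eta_q$ on the polydisc of generation $q$. Let $K\ni\lambda_0$ have generation $q+1$.

Proposition 2.5(b) and Corollary 3.3 provide real columns $g_n$ for $F'(U(\lambda_0))$, for all $n\in\mathbb O$ with $|n|\le3^q$. They satisfy $\|g_n\|\le\exp(q^{3\alpha})$ and are supported within $q^{11\alpha}$ of $n$. Put
$$R_n=F'(U_q(\lambda))g_n-\chi_n,\qquad\lambda\in K^*,$$
where $\chi_n=\mathbf 1_n$ for $|n|>\delta^{-c_0}$.

On the supports of the columns, the two operators differ in norm by at most
$$C\big(9^q\ell_{q+1}+\ell_{q+1}/\ell_q+\eta_q^{9/10}\big)\ll\exp(-q^{3\alpha}).$$
Hence $\|R_n\|\le1/3$.

Let $\rho=(\rho_q+\rho_{q+1})/2$ and $L=q^{14\alpha}$. At distance more than $L$ from $n$, only $f'_\varepsilon(U_q)*g_n$ contributes to $R_n$. Since $\|f'_\varepsilon(U_q)\|_{\rho_q}\le C$,
$$\sum_{|x|>L}e^{\rho|x|^{1/2}}|R_n(n+x)|\le C\exp\big(q^{3\alpha}+2q^{11\alpha/2}-(\rho_q-\rho)q^{7\alpha}\big)\le\tfrac1{10}.\tag{4.2}$$

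Introduce the subadditive function
$$\varphi(x)=\min\big(\rho|x|^{1/2},\ |x|/(10L)\big),$$
and let $\|\cdot\|_\varphi$ be the $\ell^1$ norm with weight $e^\varphi$. Then
$$\|\cdot\|_\varphi\le\|\cdot\|_\rho\le e^{10L}\|\cdot\|_\varphi .$$

Let $\Pi$ be the restriction to $|n|\le3^q$. For even $w=\Pi w$, let $Gw$ and $Rw$ be the even parts of $\sum w(n)g_n$ and $\sum w(n)R_n$. Since $F'(U_q)$ commutes with $n\mapsto-n$,
$$F'(U_q)Gw=w+Rw.$$
By (4.2),
$$\|Rw\|_\varphi\le\big(\tfrac13e^{1/10}+\tfrac1{10}\big)\|w\|_\varphi\le\tfrac12\|w\|_\varphi.$$

Solve $w+\Pi Rw=-\Pi F(U_q)$ by a Neumann series, and put $W=Gw$. Then $W$ is holomorphic on $K^*$ and real for real $\lambda$. Moreover
$$\|w\|_\varphi\le2\eta_q,\qquad\|W\|_\rho\le e^{11L}\eta_q\le\eta_q^{9/10}.$$
We have $F(U_q)+F'(U_q)W=(1-\Pi)(F(U_q)+Rw)$. Therefore
$$\|F(U_q+W)\|_{\rho_{q+1}}\le2\eta_q\exp\Big(10L-\frac{3^{q/2}}{2q(q+1)}\Big)+C\eta_q^{9/5}\le\eta_{q+1},$$
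because $\sqrt3>3/2$. This is (4.1). The vector $\omega$ is Diophantine since $\mathcal G_\varepsilon\subset\mathcal D$. $\square$

## 5. The $Q$-equations and the cubic nonlinearity

We write $\langle\cdot\rangle$ for the mean over a period.

**Proposition 5.1.** *For all $b,p\ge1$, system (1.6) has a non-degenerate solution in which each $V_k$ has minimal period $2\pi$ and $V_k(0)>0$.*

*Proof.* Let $y$ solve $\ddot y+y^{2p+1}=0$ with $y(0)=1$ and $\dot y(0)=0$. Rescaling its period to $2\pi$ gives a solution $(\nu_1,v)$ for $b=1$. The even solutions of the linearized equation are the multiples of $y+pt\dot y$, which is not periodic. So $v$ is non-degenerate.

Let $b\ge2$, keep $\nu_1$ fixed, and put $\Phi(y)=(2p+1)y^{2p}$. For $k\ge2$ write $V_k=a_kW_k$, where the first harmonic of $W_k$ is $\cos\theta_k$. Divide the $k$-th equation by $a_k$. By antiperiodicity, the resulting system is polynomial in $I_k=a_k^2$. At $I=0$ it reads
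$$\nu_1V_1''+V_1^{2p+1}=0,\qquad\nu_kW_k''+\langle\Phi(V_1)\rangle W_k=0.$$

It is solved by $V_1=v$, $W_k=\cos\theta_k$ and $\nu_k=\langle\Phi(v)\rangle$. The derivative in $(V_1,(W_k,\nu_k)_{k\geq2})$ is triangular and invertible. So the solution continues analytically in $I$.

For small positive $I$, the variables $(V_1,W,I)$ are local coordinates for $V$. A kernel vector of the linearization of (1.6) is therefore a tangent vector to this family along which $\nu$ is stationary. Hence it suffices to prove that $(\partial\nu_k/\partial I_l)_{k,l\ge2}$ is invertible at $I=0$.

Put $\mu=\frac14\sum_{k\ge2}I_k$ and $c_*=\langle\Phi''(v)\rangle>0$. Up to $O(|I|^2)$, the first equation and the first harmonics of the others give
$$\nu_1V_1''+V_1^{2p+1}+\mu\Phi'(V_1)=0,\qquad\nu_k=\langle\Phi(V_1)\rangle+c_*(\mu-I_k/8).$$
Let $e_*=-\frac d{d\mu}\langle\Phi(V_1)\rangle$ at $\mu=0$. Then
$$\Big(\frac{\partial\nu_k}{\partial I_l}\Big)=-\frac{c_*}8\,\mathrm{Id}-\frac{e_*-c_*}4\,\mathsf 1,\tag{5.1}$$
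where $\mathsf 1$ is the matrix with all entries equal to $1$. We show that $e_*>c_*$, which makes (5.1) negative definite.

Consider the Hamiltonian
$$\mathcal H=\frac{\dot y^2}2+\frac{y^{2p+2}}{2p+2}+\mu\Phi(y).$$
For a function $g(y)$ let $T_g(E,\mu)=\oint g\,dt$, taken over the orbit $\mathcal H=E$. Since $T_g=\partial_E\iint_{\mathcal H\le E}g$, we have
$$\partial_\mu T_g=-\partial_ET_{g\Phi}.$$

At $\mu=0$, the functions $T_1$, $T_\Phi$ and $T_{\Phi^2}$ are homogeneous in $E$. Their degrees are $-1$, $1$ and $3$ times $p/(2p+2)$. At our energy $E=1/(2p+2)$, their $E$-derivatives are therefore $-pT_1$, $pT_\Phi$ and $3pT_{\Phi^2}$. Keeping the period $T_1$ fixed gives $dE/d\mu=-\langle\Phi\rangle$. It follows that
$$e_*=p\langle\Phi\rangle^2+3p\langle\Phi^2\rangle .$$

Finally, average the derivative of $y^{2p-1}\dot y$, using $\dot y^2=(1-y^{2p+2})/(p+1)$. This gives $3p\langle y^{4p}\rangle=(2p-1)\langle y^{2p-2}\rangle$. Hence
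$$3p\langle\Phi^2\rangle=\frac{2p+1}{2p}\,c_*>c_*.\qquad\square$$

*Proof of Theorem 3.* For $p=1$, system (1.6) is
$$\nu_kV_k''+\mu_kV_k+V_k^3=0,\qquad\mu_k=3\sum_{l\ne k}w_l,\quad w_l=\langle V_l^2\rangle.\tag{5.2}$$
Let $Y(\theta;a,\mu,\nu)$ solve $\nu Y''+\mu Y+Y^3=0$ with $Y(0)=a>0$ and $Y'(0)=0$. It has minimal period $2\pi$ for exactly one $\nu=\nu(a,\mu)>0$. This analytic function is determined locally by $Y(\pi/2)=0$, where $\partial_\nu Y(\pi/2)\neq0$.

The substitution $Y=a\sin\phi$ gives
$$\langle Y^2\rangle=a^2\,\frac{\int_0^{2\pi}\varrho\sin^2\phi\,d\phi}{\int_0^{2\pi}\varrho\,d\phi},\qquad\varrho=\Big(\mu+\frac{a^2}2(1+\sin^2\phi)\Big)^{-1/2}.$$
Since $-1\le a\partial_a\log\varrho\le0$, we get $a\partial_a\log\langle Y^2\rangle\ge1$. So $(w_k,\mu_k)$ determines $V_k(0)$ uniquely and analytically. This gives the analytic family $(\nu(w),V(w))$ on $(0,\infty)^b$.

Let $h$ lie in the kernel of the linearization of (5.2). Put $\dot w_l=2\langle V_lh_l\rangle$ and $\dot\mu_k=3\sum_{l\neq k}\dot w_l$. Uniqueness for the linear ODE gives
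$$h_k=h_k(0)\,\partial_aY+\dot\mu_k\,\partial_\mu Y.$$
The symmetries force $h_k(\pi/2)=0$. This says that the corresponding variation of $\nu(a,\mu)$ vanishes. Hence $h=dV(w)\dot w$ and $d\nu(w)\dot w=0$.

Conversely, each nonzero $\dot w\in\ker d\nu(w)$ gives a nonzero kernel vector $dV(w)\dot w$. So non-degeneracy is equivalent to $\det d\nu(w)\neq0$. This analytic function does not vanish identically, by Proposition 5.1. $\square$
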